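\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calE}{\mathcal E}
\newcommand{\calX}{\mathcal X}
\newcommand{\calJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Speed of KPP Fronts in Strong Random Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the speed of KPP fronts in a planar random incompressible flow grows with the amplitude $A$ of the flow. For a stream function with independent values on the triangular lattice, this speed is $A^{5/13+o(1)}$. We also prove that the effective diffusivity of the flow is $A^{10/13+o(1)}$, the law predicted by Isichenko, Kalda, and their collaborators around 1990.
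\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{S1}

A flame or an invading population carried by a fluid is commonly modeled by the equation
\begin{equation}\label{1.1}
u_t+Av(x,\omega)\cdot\nabla u=\Delta u+f(t,x,u).
\end{equation}
Here $u\in[0,1]$ is a normalized temperature or density, $v$ is a random divergence-free velocity field, and $A\ge1$ is its amplitude. We will consider \eqref{1.1} for $(t,x)\in\bbR^+\times\bbR^2$.

On large scales such equations homogenize. For KPP reactions in time-periodic, spatially stationary ergodic media with drifts below an explicit threshold, Zlato\v s \cite{Zla22} proved that an initially burned region $G$ grows in time $t$ into $G+t\calS$, where $\calS$ is a deterministic convex set called the {\it Wulff shape}. The effective dynamic is thus encoded in $\calS$. But $\calS$ comes from a subadditive ergodic theorem, which says little about its size. The basic quantitative question of turbulent combustion is how large $\calS$ becomes when the flow is strong.

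We answer this question for the following flow, which has a finite range of dependence.

\begin{definition}\label{D1.1}
Let $\bbT\ni0$ be the triangular lattice with unit edges, and let $\{\psi_z\}_{z\in\bbT}$ be independent and uniformly distributed on $[-1,1]$. The {\it stream function} $\psi:\bbR^2\to[-1,1]$ takes the value $\psi_z$ at each site $z$ and is affine on each lattice triangle. We let $v:=\nabla^\perp\psi=(-\psi_{x_2},\psi_{x_1})$.
\end{definition}

The field $v$ is bounded and divergence-free, and it becomes stationary ergodic after a uniformly random translation. We will assume that $f$ is Lipschitz, $f(\cdot,\cdot,1)\equiv0$, and
\begin{equation}\label{1.2}
f_0(u)\le f(t,x,u)\le\Lambda u ,
\end{equation}
where $\Lambda>0$ and $f_0$ is a Lipschitz function that is positive on $(0,1)$, vanishes at $0$ and $1$, and satisfies $\liminf_{u\to0}f_0(u)/u>0$. This includes the KPP reactions from \cite{Zla22}, as well as non-degenerate monostable ones. No stationarity of $f$ is needed. The following is our main result.

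\begin{theorem}\label{T1.2}
For each $\beta>0$ there is $A_0=A_0(\beta,f_0,\Lambda)$ such that for each $A\ge A_0$, the following holds almost surely. If $f$ is as above and $u$ solves \eqref{1.1} with a compactly supported initial datum $0\le u(0,\cdot)\le1$ that is not a.e.\ zero, then
\[
\lim_{t\to\infty}\ \inf_{|x|\le A^{5/13-\beta}t}u(t,x)=1
\qquad\text{and}\qquad
\lim_{t\to\infty}\ \sup_{|x|\ge A^{5/13+\beta}t}u(t,x)=0 .
\]
\end{theorem}

{\it Remark.} The theorem does not presuppose existence of a Wulff shape. Whenever $\calS$ exists, it lies between two origin-centered balls with radii $A^{5/13+o(1)}$. Hence the effective speeds $c^*(e)=\sup_{y\in\calS}y\cdot e$ from \cite{Zla22} are $A^{5/13+o(1)}$ in all directions.
\smallskip

Our second result concerns the linear operator
\[
\calL g:=\Delta g-Av\cdot\nabla g=\nabla\cdot(\nabla g+A\psi\nabla^\perp g).
\]
It is in divergence form with bounded coefficients, so classical homogenization theory applies (see \cite{JKO}). For each unit vector $e$, there is almost surely a function $g$ such that
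\begin{equation}\label{1.3}
\calL g=0,\qquad g(x)=e\cdot x+o(|x|),\qquad \lim_{s\to\infty}\frac1{|B_s|}\int_{B_s}|\nabla g|^2dx=D(A).
\end{equation}
The {\it effective diffusivity} $D(A)$ is deterministic, and it does not depend on $e$ because the law of $\psi$ is invariant under rotation by $\frac\pi3$. In the diffusive scaling, $\calL$ homogenizes to $D(A)\Delta$.

\begin{theorem}\label{T1.3}
We have $D(A)=A^{10/13+o(1)}$ as $A\to\infty$.
\end{theorem}

{\it Remark.} We do not identify the sub-polynomial corrections in either theorem. Both exponents are expected to be universal among planar flows with short-range correlated stream functions. We use the triangular lattice because that is where the critical exponents of percolation are known.
\smallskip

The exponent $\frac{10}{13}$ was predicted from percolation heuristics in \cite{IKTTY,GIK} (see the review \cite{Isi}). Fannjiang and Papanicolaou \cite{FP97} studied this prediction by variational methods, under scaling assumptions on the geometry of the streamlines. We are not aware of an earlier unconditional proof for any random flow.

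Sharp rates of front speed-up are known for periodic flows. Shear flows give speeds of order $A$ \cite{CKOR}. For cellular flows, the effective diffusivity is of order $A^{1/2}$ \cite{FP94,Kor,NPR}, and the front speed $A^{1/4}$ was predicted in \cite{ABP} and established for KPP reactions by Novikov and Ryzhik \cite{NR}, following \cite{KR}. Ryzhik and Zlato\v s \cite{RZ} showed that the KPP speed is comparable to the square root of the effective diffusivity for general planar periodic flows (see also \cite{Zla10}). Our results show that this relation survives, at the level of exponents, in a random flow. There the relevant cells have sizes that diverge with $A$, so arguments on a fixed torus are unavailable. For random flows, existence of spreading speeds and homogenization were studied in \cite{LS,NX,ZZ,Zla22}. To our knowledge, Theorem \ref{T1.2} is the first result that determines the growth exponent of the speed in a random flow with a finite range of dependence.

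The exponents arise as follows \cite{Isi}. Streamlines of diameter $r$ are percolation interfaces. They have length $r^{7/4}$ and occur at levels $|\psi|\le\delta\approx r^{-3/4}$. A bundle of them carries the advective flux $A\delta$, and the diffusive conductance across it is $r^{7/4}/\delta=r^{5/2}$. These agree when $r\approx A^{4/13}$, and then both equal $A^{10/13}$.

The difficulty in making this rigorous is that streamlines do not cross, so transport over long distances requires passing from one to another at saddles of $\psi$. In Section \ref{S2} we prove that with high probability, all long streamlines in a ball are connected by a few bundles, each of nearly the predicted width and length. As in \cite{Kes,GPS}, we control the effect of a change of level by counting pivotal sites. In Section \ref{S3} we turn this into estimates for $\calL$, using flux balances in stream tubes in the spirit of \cite{KR,NPR}. The upper bound in Theorem \ref{T1.2} must also exclude fronts that ride on the thin set of long streamlines, and for this we apply these estimates on a hierarchy of scales. The theorems are proved in Section \ref{S4}.

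\section{The Network of Long Streamlines}\label{S2}

\subsection{Results from percolation}
Almost surely the values $\psi_z$ are distinct and non-zero. A level $h$ is {\it regular} if it is none of them. At level $h$, color $z$ black if $\psi_z>h$ and white otherwise. This is site percolation with parameter $\frac{1-h}2$, critical for $h=0$, and its interfaces are the level lines $\{\psi=h\}$. For $j=2,4$, let $\pi_j^h(k,l)$ be the probability that $B_l\setminus B_k$ is crossed by $j$ arms of alternating colors. Such arms exist whenever $j$ disjoint level arcs cross this annulus.

We will use the following results. The first two combine Kesten's near-critical theory \cite{Kes} with the exponents of Smirnov and Werner \cite{SW}; see \cite{Nol} for an account of (P1)--(P3).

\begin{itemize}
\item[(P1)] Let $\alpha_2:=\frac14$ and $\alpha_4:=\frac54$. For each $\beta>0$ there is $C_\beta$ such that if $1\le k\le l$ and $|h|\le l^{-3/4-\beta}$, then $\pi_j^h(k,l)\le C_\beta l^\beta(k/l)^{\alpha_j}$.

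\item[(P2)] If $\beta>0$, $l$ is large, and $h\ge l^{-3/4+\beta}$, then the probability of a black path from a given site to distance $l$ is at most $\exp(-l^\beta)$.

\item[(P3)] (Russo--Seymour--Welsh.) At level $0$, the probability of a black crossing of a large rectangle of a fixed shape is bounded below independently of its size.

\item[(P4)] (Holden, Li, and Sun \cite{HLS}.) Let $\Omega$ be a smooth Jordan domain with two marked boundary points, and color the two corresponding boundary arcs of $l\Omega$ black and white. Scale the level $0$ interface between the marked points by $l^{-1}$, and let each of its steps take a suitable deterministic time $l^{-7/4+o(1)}$. Then it converges in law, in the uniform topology, to SLE$_6$ in the natural parametrization.
\end{itemize}
We only need the asymptotic equicontinuity implied by (P4): for any $a,\beta>0$, the probability that this interface has a sub-arc of diameter at least $al$ with at most $l^{7/4-\beta}$ steps tends to $0$.

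\subsection{Strands and gates}
Fix $\eps\in(0,10^{-3})$. For a large integer $r$, called the {\it scale}, let
\begin{equation}\label{2.1}
\rho:=r^{1-2\eps},\quad m:=r^{1-8\eps},\quad n:=r^{7/4-15\eps},\quad \delta:=r^{-3/4+3\eps},\quad \delta':=r^{-3/4-25\eps}.
\end{equation}
Note that $\delta m^{3/4}=r^{-3\eps}$ and $n=m^{7/4}r^{-\eps}$. So (P1) applies, with arbitrarily small $\beta$, whenever $|h|\le\delta$ and $l\le m$.

A {\it strand} at a regular level $h$ is the set of triangles traversed by an arc of $\{\psi=h\}$. We identify it with the union of these triangles. A triangle is a {\it gate} if $|\psi|\ge\frac12$ at its three vertices and $\psi$ changes sign on it. A gate is crossed by all levels in $[-\delta,\delta]$.

All our arguments take place in bounded regions. As $h$ varies, the sites of such a region change colors one at a time, and ``just above'' or ``just below'' a value $\psi_z$ refers to this finite sequence of colorings. The {\it star} of $z$ is the union of the six triangles at $z$.

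The set $\{\psi=\psi_z\}$ leaves $z$ along $0$, $2$, $4$, or $6$ rays. Following a ray until it returns to $z$, or forever, gives a {\it branch} at $z$. A branch that returns is a {\it loop}, and is counted once for each of its two rays. The level lines just above and just below $\psi_z$ are obtained by joining the branches inside the star in cyclically adjacent pairs. The two sides of $\psi_z$ correspond to the two possible pairings.

\begin{lemma}\label{L2.1}
Suppose the branches at $z$ are divided into major and minor ones so that each minor branch is a loop, both of whose rays are minor, that encloses only minor branches. Then any two cyclically consecutive major branches are joined, on one side of $\psi_z$, by an arc that uses only the star and minor loops. The number of major branches is even, and if it is two, then they are joined in this way on both sides of $\psi_z$.
\end{lemma}

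\begin{proof}
The two rays of a minor loop and the rays it encloses form a cyclic interval of minor rays. Hence the minor rays between consecutive major rays $i<j$ are matched among themselves by loops, and $j-i$ is odd. Take the pairing containing $(i,i+1),\dots,(j-1,j)$. The level line that arrives along branch $i$ can then leave this group of rays only along branch $j$. If there are two major rays, the other gap between them corresponds to the other pairing.
\end{proof}

Call a branch {\it long} if its diameter is at least $m$, and {\it short} otherwise. Short branches are loops, and Lemma \ref{L2.1} applies to this division. A site $z$ with $|\psi_z|\le\delta$ is {\it ordinary} if it has exactly two long branches, and {\it important} if it has at least four. For ordinary $z$, let $d(z)$ be $3$ plus the largest diameter of a short loop at $z$ (and $3$ if there is none). A gate is {\it stable} if it is not crossed by a short loop at any ordinary site.

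\begin{lemma}\label{L2.2}
Let $|\psi_z|\le\delta$, with $z$ not important, and let $\Gamma$ be a strand of diameter greater than $3m$ just on one side of $\psi_z$. Then there is a strand $\Gamma'$ just on the other side that has the same stable gates. Either $\Gamma'=\Gamma$, or $z$ is an ordinary site on $\Gamma$ and the Hausdorff distance of $\Gamma$ and $\Gamma'$ is at most $2d(z)$.
\end{lemma}

\begin{proof}
If $\Gamma$ contains no triangle of the star, take $\Gamma':=\Gamma$. Otherwise its diameter forces it to contain an initial part of a long branch, so $z$ is ordinary. Remove from $\Gamma$ the triangles of the star and of the short loops. If two pieces remain, reconnect them on the other side of $\psi_z$ by Lemma \ref{L2.1}. All the removed and added triangles lie in $B_{d(z)}(z)$, and none of them is a stable gate.
\end{proof}

We refer to repeated use of this lemma as {\it tracking} a strand from one level to another.

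\subsection{Good sites}
Let $N_x(h)$ be the number of triangles in $B_{10r}(x)$ that belong to a strand at level $h$ of diameter at least $m$.

\begin{definition}\label{D2.3}
A site $x\in\bbT$ is {\it good} (at scale $r$) if the following hold.
\begin{itemize}
\item[(G1)] Each strand in $B_{10r}(x)$ of diameter at least $\rho$ has its level in $[-\frac\delta2,\frac\delta2]$ and contains at least $n$ stable gates.
\item[(G2)] The values of $\psi$ at distinct important sites in $B_{10r}(x)$ differ by more than $3\delta'$.
\item[(G3)] $\int_{-\delta}^{\delta}N_x(h)\,dh\le r^{1+6\eps}$.
\item[(G4)] $B_{r^{1-\eps}}(x)$ contains a strand at level $0$ of diameter at least $100\rho$.
\end{itemize}
We then fix one strand as in (G4) and call it the {\it base strand} of $x$.
\end{definition}

This event only depends on the sites in $B_{11r}(x)$.

\begin{proposition}\label{P2.4}
The probability that $x$ is good tends to $1$ as $r\to\infty$.
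\end{proposition}

\begin{proof}
Property (G4) follows from (P3), applied in $r^{\eps}$ disjoint regions of size $O(\rho)$. By (P1), the expectation of the integral in (G3) is at most $\delta r^{2+o(1)}m^{-1/4}=r^{1+5\eps+o(1)}$. The first claim in (G1) follows from (P2), color symmetry, and a union bound.

For (G2), let $k:=|z-z'|$ and condition on $\psi_z$ and $\psi_{z'}$. If both sites are important, each has four arms at its own level to distance $\frac13\min\{k,m\}$. If $k<\frac m6$, there are also four arms around $z$ from distance $2k$ to $\frac m3$. These events involve disjoint annuli. So the expected number of pairs violating (G2) is at most
\[
r^{2+o(1)}\delta\delta' m^{-5/4}\sum_{0<|z'|\le 20r}\min\{|z'|,m\}^{-5/4}\le r^{4+o(1)}\delta\delta' m^{-5/2}=r^{-2\eps+o(1)} .
\]

It remains to find the stable gates in (G1). We claim that for any site $y$, the following hold in $B_{30m}(y)$ with probability tending to $1$:
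\begin{itemize}
\item[(a)] there is no important site;
\item[(b)] the sum of $2d(z)$ over all ordinary sites is at most $m$;
\item[(c)] there are at most $n$ unstable gates;
\item[(d)] each strand at level $0$ of diameter at least $m$ contains at least $2n$ gates.
\end{itemize}

The expected number of important sites is at most $r^{o(1)}m^2\delta m^{-5/4}=r^{-3\eps+o(1)}$, which gives (a). An ordinary site with a short loop of diameter $k$ has four arms to distance $\frac k3$, and two arms from there to distance $\frac m3$. Hence
\[
\bbP[z\text{ is ordinary and }d(z)\ge k]\le r^{o(1)}\delta k^{-5/4}(k/m)^{1/4}=r^{o(1)}\delta m^{-1/4}k^{-1}.
\]
The sum in (b) therefore has expectation at most $r^{o(1)}\delta m^{7/4}=mr^{-3\eps+o(1)}$.

Suppose next that a triangle $T$ at distance $k$ from an ordinary site $z$ is crossed by a short loop at $z$. Then there are four arms from $z$ and two arms from $T$, both to distance $\frac k4$, and two arms around $z$ from $2k$ to $\frac m3$ (if $k<\frac m6$). This has probability at most $r^{o(1)}\delta k^{-5/4}k^{-1/4}(k/m)^{1/4}$. Summing over $T$ and $z$ gives $r^{o(1)}\delta m^{5/2}=nr^{-2\eps+o(1)}$, and (c) follows.

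For (d), call a strand {\it thin} if it has at most $m^{7/4}r^{-\eps/2}$ triangles. A strand of diameter at least $m$ crosses, in the short direction, one of a bounded number of rectangles $R$ with sides $\frac m{10}$ and $\frac{3m}{10}$. So we first show that a thin crossing of $R$ at level $0$ is unlikely. We can assume that it goes from left to right and has black sites above it.

Take a smooth convex domain of a fixed shape that contains $R$ and has the vertical sides of $R$ in its boundary. Color its boundary white, except for a black arc above $R$. Condition on the lowest thin crossing $\Gamma$ that has black sites above it. This reveals only the vertices of $\Gamma$ and the sites below it. By (P3), with conditional probability at least some $c>0$, a black path joins the black arc to the black side of $\Gamma$. The white side of $\Gamma$ is attached to the white arc at the sides of $R$. On this event, $\Gamma$ without its end triangles is therefore a sub-arc of the interface in (P4). So the probability of a thin crossing is at most $c^{-1}o(1)$.

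Now condition on the signs of all $\psi_z$. A strand with $k$ triangles contains $\frac k{13}$ vertex-disjoint ones, and these are gates independently, each with probability $\frac18$. There are $O(m^4)$ strands at level $0$ in $B_{30m}(y)$, so Chernoff's bound yields (d).

If (a)--(d) hold at $y$, then every strand $\Gamma$ at a level in $[-\delta,\delta]$ that meets $B_m(y)$ and has diameter at least $\rho$ contains $n$ stable gates. Indeed, take a sub-strand in $B_{11m}(y)$ of diameter at least $9m$, and track it to level $0$. By (a) and (b), it moves by at most $m$ in total, so it stays in $B_{12m}(y)$ with diameter at least $7m$. By (c) and (d), it ends up with at least $n$ stable gates, and these all belong to $\Gamma$.

Finally, a strand of diameter at least $\rho$ passes within distance $m$ of each site of some self-avoiding path in $\lfloor m\rfloor\bbT$ with at least $\frac{\rho}{3m}=\frac13r^{6\eps}$ sites. The event (a)--(d) only depends on $B_{40m}(y)$ and its probability tends to $1$. By counting paths, we find that with probability tending to $1$, each such path near $B_{10r}(x)$ contains a site where (a)--(d) hold. This proves (G1).
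\end{proof}

\subsection{Connectivity}
We say that two distinct gates are {\it linked at $x$} if there is an interval $J\subseteq[-\delta,\delta]$ of length $\delta'$ with the following property. For each regular $h\in J$, both gates belong to one strand at level $h$ that lies in $B_{6r}(x)$ and has diameter at least $m$. The following is the main result of this section.

\begin{proposition}\label{P2.5}
Let $r$ be large, and let $x,x'$ be good sites with $|x-x'|=r$. Let $T,T'$ be stable gates on their base strands, and let $\calX$ be any set of at most $\frac n2$ gates. Then there are gates $T=T_0,T_1,\dots,T_k=T'$ with $k\le r^{47\eps}$ such that consecutive ones are linked at $x$ and $T_1,\dots,T_{k-1}\notin\calX$.
\end{proposition}

\begin{proof}
All balls below are centered at $x$. Call a strand {\it large} if it lies in $B_{5r}$ and has diameter at least $4\rho$. Call two stable gates {\it adjacent} if they belong to a common large strand.

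\smallskip
{\it Step 1. Adjacent gates are linked.}
Let $\Gamma$ be a large strand at level $h$, so $|h|\le\frac\delta2$. By (G2), one of $[h-\delta',h]$ and $[h,h+\delta']$ contains no value of an important site in $B_{10r}$. Call it $J$, and track $\Gamma$ through $J$.

By (G1), applied to sub-strands near two extreme points, $\Gamma$ contains two stable gates at distance at least $\rho$. Stable gates are preserved, so the diameter stays at least $\rho>3m$. The strand also stays in $B_{6r}$. Otherwise, at the first step at which it leaves, it has a sub-strand of diameter at least $\rho$ in $B_{10r}\setminus B_{5r}$, and so it has acquired a new stable gate by (G1). Hence any two stable gates of $\Gamma$ are linked.

This also shows that each stable gate on a large strand is counted in $N_x(h)$ for an interval of levels of length $\delta'$. By (G3), the number of such gates is at most
\begin{equation}\label{2.2}
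r^{1+6\eps}/\delta'=r^{7/4+31\eps}.
\end{equation}

{\it Step 2. A chain exists.}
Consider the adjacency graph on the stable gates outside $\calX$. By (G1), each large strand contains such gates, and they all lie in one component of this graph. We call it the component of the strand. We will show that the two base strands have the same component.

Let $H$ be the lattice hexagon with center $x$ and side $3r$, which contains both base strands. A {\it contour} is a connected component of a level set of $\psi|_H$. Since $H$ is simply connected, the contours form a finite tree (the contour tree, see \cite{CSA}). Its nodes are the contours that contain a site, and all contours along one of its edges traverse the same triangles. If the base strands lie on the same contour, we are done. Otherwise, consider the path in the tree between their contours.

Each site-free contour in the interior of this path separates the two base strands in $H$. Its diameter is therefore at least $30\rho$. Indeed, a closed curve or a crosscut of $H$ with diameter $d<30\rho$ cuts off a piece of diameter at most $3d$, which cannot contain a base strand. So each edge of the path gives a large strand. It suffices to show that two edges meeting at a node, which contains a site $z$, have the same component.

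Truncate the branches at $z$ when they leave $B_{4r}$, and call them major if they then have diameter at least $10\rho$. Lemma \ref{L2.1} applies to this division. Outside the star, each major branch is a large strand at levels near $\psi_z$, so it has a component. Consecutive major branches are parts of a single large strand by Lemma \ref{L2.1}. So all major branches have the same component.

The strand given by either of our two edges consists of triangles of the star and of the truncated branches. It has a point at distance at least $14\rho$ from $z$. Hence it shares with some major branch a sub-strand of diameter at least $\rho$, and by (G1) it shares with it a stable gate outside $\calX$. So both edges have the component of the major branches.

\smallskip
{\it Step 3. The chain is short.}
By Step 2, there is a chain $T=T_0,\dots,T_k=T'$ of successively adjacent gates with $T_1,\dots,T_{k-1}\notin\calX$. Take a shortest one, and let $\Gamma_i$ be a large strand containing $T_{i-1}$ and $T_i$. If $j\ge i+2$, then $\Gamma_i$ and $\Gamma_j$ share no stable gate outside $\calX$, as otherwise the chain could be shortened. So $\Gamma_1,\Gamma_3,\dots$ contain disjoint sets of at least $\frac n2$ stable gates each. Now \eqref{2.2} gives $k\le4r^{7/4+31\eps}/n\le r^{47\eps}$.
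\end{proof}

\section{Estimates along Stream Tubes}\label{S3}

In this section we assume that
\[
r^{13/4}\le A .
\]
We write $X\lesssim Y$ if $X\le r^{C\eps}Y$ for an absolute constant $C$ and all $r$ that are large enough, depending only on $\eps$. In particular, $r^{5/2}\lesssim A\delta'$.

Our functions $g$ will be in $W^{2,3}_{\rm loc}$ and hence $C^1$. This holds for the solutions considered below because $v$ is bounded. Let $V$ be a polygonal Jordan domain with outer normal $\nu$. Then $v\cdot\nu\,ds=-d\psi$ on the positively oriented boundary, so
\begin{equation}\label{3.1}
\int_V\calL g\,dx=\int_{\partial V}\partial_\nu g\,ds+A\int_{\partial V}g\,d\psi .
\end{equation}
We will measure $g$ near a site $x$ by
\begin{equation}\label{3.2}
\eta(x):=r^{-5/4}\|\nabla g\|_{L^2(B_{50r}(x))}+r^{-5/2}\|\calL g\|_{L^1(B_{50r}(x))}.
\end{equation}
A site $x$ is {\it excellent} (at scale $r$) if all sites of $x+r\bbT$ in $B_{30r}(x)$ are good. The probability of this tends to $1$ as $r\to\infty$.

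\subsection{Tubes}
Given $g$, we make the following choices. In a gate $T$ we have $1\le|\nabla\psi|\le C$. So $T$ contains a rectangle with one side of length at least $C^{-1}$ that is foliated by segments parallel to $\nabla\psi$, on each of which $\psi$ runs from $-\delta$ to $\delta$. By Fubini's theorem and the Cauchy--Schwarz inequality, one of these segments $\sigma_T$ satisfies
\begin{equation}\label{3.3}
\int_{\sigma_T}|\nabla g|\,ds\le C\delta^{1/2}\|\nabla g\|_{L^2(T)}.
\end{equation}
We call it the {\it transversal} of $T$.

For a good site $y$, let $\calX_y$ be the set of gates $T\subseteq B_{10r}(y)$ such that
\[
\|\nabla g\|^2_{L^2(T)}>2n^{-1}\|\nabla g\|^2_{L^2(B_{10r}(y))}.
\]
It has at most $\frac n2$ elements. Choose a stable gate $T_y\notin\calX_y$ on the base strand of $y$, and let $y^*\in B_{r^{1-\eps}}(y)$ be the midpoint of its transversal. For each pair $(y,y')$ of good sites at distance $r$, fix a chain from $T_y$ to $T_{y'}$ as in Proposition \ref{P2.5}, with $\calX=\calX_y$.

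Let $T,T'$ be consecutive gates of this chain, linked through an interval $J$. Let $\Sigma_h$ be the part of $\{\psi=h\}$ in the triangles counted by $N_y(h)$. The coarea formula, the Cauchy--Schwarz inequality, and (G3) give
\[
\int_J\int_{\Sigma_h}|\nabla g|\,ds\,dh\le C\|\nabla g\|_{L^2(B_{10r}(y))}\Big(\int_JN_y(h)\,dh\Big)^{1/2}\lesssim r^{1/2}\|\nabla g\|_{L^2(B_{10r}(y))}.
\]
So there are regular levels $h$ in the first third of $J$ and $h'$ in its last third such that
\begin{equation}\label{3.4}
\int_{\Sigma_h\cup\Sigma_{h'}}|\nabla g|\,ds\lesssim r^{5/4}\|\nabla g\|_{L^2(B_{10r}(y))}.
\end{equation}
The level arcs from $\sigma_T$ to $\sigma_{T'}$ at these two levels are disjoint, and they meet the two transversals only at their endpoints. Together with segments of the transversals, they bound a Jordan domain $R\subseteq B_{6r}(y)$, which we call a {\it tube}. The two level arcs are its {\it sides}, and the two segments are its {\it ends}. Along $\partial R$, the function $\psi$ increases by $h'-h\ge\frac{\delta'}3$ on one end, decreases by the same amount on the other, and is constant on the sides.

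\begin{lemma}\label{L3.1}
Let $x$ be excellent, and consider the chains of all neighboring pairs of sites of $x+r\bbT$ in $B_{30r}(x)$. All their transversals $\sigma$ and tubes $R$ satisfy
\begin{equation}\label{3.5}
\int_\sigma|\nabla g|\,ds\lesssim\eta(x),\qquad \int_{\partial R}|\nabla g|\,ds\lesssim r^{5/2}\eta(x),\qquad \sup_\sigma|g-g(x^*)|\lesssim\eta(x).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{3.3}, the definition of $\calX_y$, and $(\delta/n)^{1/2}\lesssim r^{-5/4}$. The second follows from the first and \eqref{3.4}. Let $\bar g$ and $\bar g'$ be the averages of $g$ over the two ends of a tube $R$. Then \eqref{3.1} gives
\[
\frac{A\delta'}3|\bar g-\bar g'|\le\int_{\partial R}|\nabla g|\,ds+\int_R|\calL g|\,dx\lesssim r^{5/2}\eta(x),
\]
so $|\bar g-\bar g'|\lesssim\eta(x)$. Each of our transversals is connected to $\sigma_{T_x}$ by at most $Cr^{47\eps}$ tubes, and the third bound follows.
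\end{proof}

\subsection{Bounds on subsolutions}
The maximum principle extends the last bound from the transversals to a whole ball.

\begin{lemma}\label{L3.2}
If $x$ is excellent and $\calL g\ge0$ on $B_{50r}(x)$, then $\sup_{B_{10r}(x)}g-g(x^*)\lesssim\eta(x)$.
\end{lemma}

\begin{proof}
Let $M<\sup_{B_{10r}(x)}g$. By the maximum principle, $\{g>M\}$ contains a simple polygonal path $\gamma$ from $B_{10r}(x)$ to $\partial B_{30r}(x)$. Consider the chains of the consecutive pairs of sites of $x+r\bbT$ on the hexagon with center $x$ and side $20r$. If $\gamma$ meets one of their transversals, then $M-g(x^*)\lesssim\eta(x)$ by \eqref{3.5}. So assume that it does not.

Then a sub-path of $\gamma$ crosses one of their tubes $R$ from one side to the other. Otherwise each tube would contain a path between its ends that avoids $\gamma$. Joining these along the transversals would give a closed curve that avoids $\gamma$. But the tubes of a pair $(y,y')$ lie in $B_{6r}(y)$, so this curve lies in $B_{26r}(x)\setminus B_{10r}(x)$ and winds once around $x$, a contradiction.

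This sub-path divides $R$ in two. Let $V$ be the part containing the end $\sigma'$ on which $\psi$ decreases along the positively oriented boundary. Take a smooth convex $\Phi\ge0$ with $-1\le\Phi'\le0$ that vanishes on $[M,\infty)$. Then $\Phi(g)$ vanishes near $\gamma$ and $\calL\Phi(g)\ge-|\calL g|$. Hence \eqref{3.1} for $\Phi(g)$ gives
\[
\frac{A\delta'}3\min_{\sigma'}\Phi(g)\le\int_{\partial R}|\nabla g|\,ds+\int_R|\calL g|\,dx\lesssim r^{5/2}\eta(x).
\]
Letting $\Phi(s)\to(M-s)_+$ yields $M-\max_{\sigma'}g\lesssim\eta(x)$, and \eqref{3.5} finishes the proof.
\end{proof}

We next iterate this over scales. Let $r_0:=r$ and $r_{j+1}:=\lceil r_j^{1-\eps}\rceil$, and let $q$ be the first index with $r_q\le r^\eps$. Then $q$ is bounded in terms of $\eps$, and $r_q\ge r^{\eps/2}$. We call $x$ {\it open} if it is excellent at scale $r$, and at least half of the sites $y\in\bbT\cap B_r(x)$ are excellent at all the scales $r_0,\dots,r_{q-1}$. This event only depends on $B_{50r}(x)$, and Proposition \ref{P2.4} and Markov's inequality show that
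\begin{equation}\label{3.6}
\lim_{r\to\infty}\bbP[x\text{ is open}]=1 .
\end{equation}

Let $\calE(V):=\int_V(|\nabla g|^2+g^2)\,dx$. If $\calL g\ge0$ on $B_{2s}(y)$ with $s\ge1$, then
\begin{equation}\label{3.7}
\sup_{B_s(y)}g\le C\calE(B_{2s}(y))^{1/2},
\end{equation}
with $C$ independent of $A$. Indeed, Fubini's theorem gives a circle with center $y$ and radius in $(s,2s)$ on which $|g|$ satisfies this bound, and the maximum principle applies inside it. The next lemma gains almost a full factor of $r$ over \eqref{3.7}.

\begin{lemma}\label{L3.3}
If $x$ is open and $\calL g=g\ge0$ on $B_{60r}(x)$, then
\[
\eta(x)\lesssim r^{-5/4}\calE(B_{60r}(x))^{1/2}\qquad\text{and}\qquad \sup_{B_{8r}(x)}g\lesssim r^{-1}\calE(B_{60r}(x))^{1/2}.
\]
\end{lemma}

\begin{proof}
The first claim holds because $\|\calL g\|_{L^1(B_{50r}(x))}\le Cr\|g\|_{L^2(B_{50r}(x))}$, and the same computation applies at each scale. Let $y\in\bbT\cap B_r(x)$ be excellent at the scales $r_0,\dots,r_{q-1}$. Each of these satisfies $r_j^{13/4}\le A$, and the point $y^*$ at scale $r_j$ lies in $B_{r_{j+1}}(y)$. So Lemma \ref{L3.2} gives
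\[
\sup_{B_{10r_j}(y)}g-\sup_{B_{r_{j+1}}(y)}g\lesssim r_j^{-5/4}\calE(B_{50r_j}(y))^{1/2}.
\]
Summing over $j$ and using \eqref{3.7} with $s=r_q$, we obtain
\[
\sup_{B_{8r}(x)}g^2\lesssim\sum_{j<q}r_j^{-5/2}\calE(B_{50r_j}(y))+\calE(B_{2r_q}(y)).
\]
Now average over the at least $C^{-1}r^2$ admissible sites $y$. The average of $\calE(B_s(y))$ is at most $Cs^2r^{-2}\calE(B_{60r}(x))$ for $1\le s\le50r$. Since $r_j^{2-5/2}\le1$ and $r_q^2\le r^{2\eps}$, the second claim follows.
\end{proof}

\subsection{Curves with small flux}
From now on we let
\begin{equation}\label{3.8}
r:=\lfloor A^{4/13}\rfloor ,
\end{equation}
so that we also have $A\delta\lesssim r^{5/2}$.

\begin{lemma}\label{L3.4}
Let $x_1,\dots,x_k$ be a circuit of excellent sites of $r\bbT$ that surrounds $B_{100r}$. Then there is a polygonal Jordan curve $\calJ$ that surrounds the origin, lies in $\bigcup_iB_{6r}(x_i)$, and satisfies
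\begin{equation}\label{3.9}
\left|\int_\calJ g\,\partial_\nu g\,ds+\frac A2\int_\calJ g^2d\psi\right|\lesssim r^{5/2}\sum_{i=1}^k\eta(x_i)\sup_{B_{8r}(x_i)}|g| .
\end{equation}
\end{lemma}

\begin{proof}
Take the chains of the pairs $(x_i,x_{i+1})$, with $x_{k+1}:=x_1$, and select one side of each tube. Joining these sides along the transversals gives a closed polygonal curve that winds once around the origin. So it contains a Jordan curve $\calJ$ surrounding the origin.

Distinct transversals are disjoint, and level arcs at different levels are disjoint. Hence $\calJ$ splits into pieces of two kinds: segments of transversals, and sub-arcs of selected sides whose two endpoints lie on transversals. Assign each piece to an index $i$ whose chain contains the corresponding transversal or side. A side meets each transversal at most once, and only chains of sites within distance $12r$ of $x_i$ enter $B_{6r}(x_i)$. So the number of pieces assigned to $i$ is $\lesssim1$, and Lemma \ref{L3.1} at $x_i$ applies to all the transversals they meet.

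The first integral in \eqref{3.9} is now estimated by the first two bounds in \eqref{3.5}. For the second, we write $\int_\calJ g^2d\psi=-\int_\calJ\psi\,d(g^2)$ and note that $|\psi|\le\delta$ on $\calJ$. A piece of a transversal contributes at most $2\delta\sup|g|\int_\sigma|\nabla g|\,ds$. On a level arc with endpoints $p,p'$, the function $\psi$ is constant, so this piece contributes at most $\delta|g(p)^2-g(p')^2|$. By \eqref{3.5}, both are $\lesssim\delta\eta(x_i)\sup_{B_{8r}(x_i)}|g|$. Since $A\delta\lesssim r^{5/2}$, the claim follows.
\end{proof}

By \eqref{3.1} for $\frac12g^2$, the left-hand side of \eqref{3.9} equals
\begin{equation}\label{3.10}
\left|\int_{{\rm int}\,\calJ}\big(|\nabla g|^2+g\calL g\big)\,dx\right| .
\end{equation}

\section{Proofs of Theorems \ref{T1.2} and \ref{T1.3}}\label{S4}

Fix $\eps$, let $A$ be large, and define $r$ by \eqref{3.8}. The events that the sites of $r\bbT$ are open have a range of dependence bounded by an absolute number of steps of this lattice. By \eqref{3.6}, a given self-avoiding path with $k$ sites therefore has at least $\frac k2$ non-open sites with probability at most $20^{-k}$. Counting paths and applying the Borel--Cantelli lemma gives the following. Almost surely, for all large $N$, at least half of the sites are open on each self-avoiding path in $r\bbT\cap B_{10Nr}$ with at least $(\log N)^2$ sites.

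Menger's theorem and planar duality then yield, for each $\theta\in(0,1)$ and all large $N$:
\begin{itemize}
\item[(O1)] There are at least $\frac N2$ disjoint open circuits in $r\bbT$ that lie between the origin-centered lattice hexagons with sides $Nr$ and $2Nr$, and surround the former.
\item[(O2)] Each parallelogram of $r\bbT$ in $B_{10Nr}$ that is $\lceil\theta N\rceil$ sites wide has at least $\frac{\theta N}2$ disjoint open lengthwise crossings.
\end{itemize}
We fix $\omega$ for which this holds. Below, $C$ denotes absolute constants, while $C_A$ and $c_A>0$ may depend on $A$, $\omega$, $f_0$, and the initial datum.

\subsection{Proof of Theorem \ref{T1.3}}
Let $g$ be as in \eqref{1.3}, and write $D:=D(A)\ge1$. For large $N$, the Cauchy--Schwarz inequality gives
\[
\sum_{x\in r\bbT,\ |x|\le2Nr}\eta(x)\le Cr^{-5/4}N\|\nabla g\|_{L^2(B_{3Nr})}\le CN^2r^{-1/4}D^{1/2}.
\]
So one of the circuits $x_1,\dots,x_k$ in (O1) satisfies
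\[
\sum_i\eta(x_i)\le CNr^{-1/4}D^{1/2}.
\]
Since $g(x)=e\cdot x+o(|x|)$, the values $g(x_i^*)$ oscillate by at least $Nr$. Lemma \ref{L3.1} therefore gives $Nr\lesssim Nr^{-1/4}D^{1/2}$, that is, $r^{5/2}\lesssim D$.

On the other hand, the curve from Lemma \ref{L3.4} surrounds $B_{Nr/2}$, and $|g|\le3Nr$ near the circuit. So \eqref{3.9} and \eqref{3.10} give
\[
DN^2r^2\lesssim r^{5/2}\cdot Nr\cdot Nr^{-1/4}D^{1/2},
\]
that is, $D\lesssim r^{5/2}$. As $r^{5/2}=(1+o(1))A^{10/13}$ and $\eps$ is arbitrary, the theorem follows. \qed

\subsection{Decay of the resolvent}
Let $P_t:=e^{t\calL}$ and
\[
U:=\int_0^\infty e^{-t}P_t\chi_{B_1}\,dt .
\]
Then $U\in H^1(\bbR^2)$ is continuous and positive, and $U-\calL U=\chi_{B_1}$.

\begin{proposition}\label{P4.1}
Almost surely, all large $|x|$ satisfy
\[
\exp\big(-r^{-5/4+C\eps}|x|\big)\le U(x)\le\exp\big(-r^{-5/4-C\eps}|x|\big).
\]
\end{proposition}

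\begin{proof}
{\it The upper bound.} Let $g:=U$. The circuits in (O1) are nested. Keeping every thousandth one, we obtain at least $C^{-1}N$ nested circuits at mutual distances greater than $300r$. Let $\calJ_1,\calJ_2,\dots$ be the corresponding curves from Lemma \ref{L3.4}, ordered outwards, and let $E_i:=\calE({\rm ext}\,\calJ_i)$.

We have $\calL U=U$ outside $B_1$. Apply \eqref{3.1} for $\frac12U^2$ between $\calJ_i$ and large squares. The boundary terms on the squares vanish along a sequence because $U\in H^1(\bbR^2)$. So $E_i$ equals the left-hand side of \eqref{3.9} for $\calJ_i$. Lemmas \ref{L3.3} and \ref{L3.4} now give
\[
E_{i+1}\le E_i\lesssim r^{5/2}\,r^{-5/4}\,r^{-1}\sum_{y}\calE(B_{60r}(y))\le Cr^{1/4}(E_{i-1}-E_{i+1}),
\]
where $y$ runs over the $i$-th circuit. Hence $E_{i+1}\le(1-r^{-1/4-C\eps})E_{i-1}$, and so
\[
\calE(\bbR^2\setminus B_{3Nr})\le\|U\|_{H^1}^2\exp\big(-Nr^{-1/4-C\eps}\big)
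\]
for all large $N$. The upper bound follows from this and \eqref{3.7} with $s=1$.

\smallskip
{\it The lower bound.} We use Moser's logarithmic estimate. The function $g:=\log U$ satisfies
\[
\calL g=1-|\nabla g|^2-U^{-1}\chi_{B_1}.
\]
Testing this with the square of a cutoff function $\phi$ and using $|\psi|\le1$ yields
\[
\int\phi^2|\nabla g|^2dx\le2\int\phi^2dx+CA^2\int|\nabla\phi|^2dx .
\]
Therefore, on each ball $B$ with a large enough radius $s$ (depending on $A$ and $\omega$),
\begin{equation}\label{4.1}
\int_B\big(|\nabla g|^2+|\calL g|\big)\,dx\le Cs^2 .
\end{equation}
The Harnack inequality also gives $|g(p)-g(p')|\le C_A(1+|p-p'|)$ for all $p,p'\in\bbR^2$.

Let $N:=\lceil|x|/r\rceil$ and $\theta\in(0,1)$. Join $0$ to $x$ by two segments parallel to lattice directions. Along either segment, take a parallelogram as in (O2). It has at most $C\theta N^2$ sites, and its $50r$-neighborhood is covered by $C\theta^{-1}$ balls of radius $\theta Nr$. By \eqref{4.1} and the Cauchy--Schwarz inequality, the sum of $\eta$ over its sites is at most
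\[
C\theta N^2\big(r^{-5/4}r+r^{-5/2}r^2\big)\le C\theta N^2r^{-1/4}.
\]
So the sum of $\eta$ along one of its open crossings is at most $CNr^{-1/4}$. Lemma \ref{L3.1} bounds the change of $g$ along this crossing, and its endpoints are within distance $C\theta Nr$ of those of the segment. Thus
\[
|g(x)-g(0)|\le r^{C\eps}Nr^{-1/4}+C_A\theta Nr
\]
for all large $|x|$. Choosing $\theta$ small enough, depending on $C_A$ and $r$, finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1.2}}
Choose $\eps$ so small that for all large $A$, Proposition \ref{P4.1} gives
\begin{equation}\label{4.2}
e^{-\kappa_+|x|}\le U(x)\le e^{-\kappa_-|x|},\qquad\kappa_\pm:=A^{-5/13\pm\beta/2},
\end{equation}
for all large $|x|$.

The function $e^{(1+\Lambda)t}U(x)$ is a supersolution to $w_t=\calL w+\Lambda w$, and $u$ is a subsolution by \eqref{1.2}. Since $U$ is positive and $u(0,\cdot)$ is compactly supported, we obtain
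\[
u(t,x)\le C_Ae^{(1+\Lambda)t-\kappa_-|x|}.
\]
This proves the second claim once $A^{\beta/2}>1+\Lambda$.

For the first claim we use the two-sided Gaussian bounds and the parabolic Harnack inequality for $P_t$ \cite{Aro}. These hold with constants depending only on $A$, because $\psi$ is bounded. Choose $\mu,\theta_0\in(0,1)$ such that $f_0(u)\ge\mu u$ on $[0,\theta_0]$. The Gaussian lower bound gives $\tau\ge1$ such that for all $x\in\bbR^2$,
\[
P_\tau\chi_{B_1(x)}\ge c_A\tau^{-1}\ge e^{-\mu\tau/2}\qquad\text{on }B_1(x).
\]
Let $b_*:=\theta_0e^{-\mu\tau}$. If $b\le b_*$, then $be^{\mu s}P_s\chi_{B_1(x)}$ stays below $\theta_0$ for $s\in[0,\tau]$, so it is a subsolution to \eqref{1.1} on any time interval of length $\tau$. Hence $u(t,\cdot)\ge b$ on $B_1(x)$ implies $u(t+\tau,\cdot)\ge be^{\mu\tau/2}$ on $B_1(x)$. Iterating this, and using the Gaussian lower bound at intermediate times, we find $b'=b'(A,f_0)>0$ such that for all $b\in(0,1]$,
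\begin{equation}\label{4.3}
u(t,\cdot)\ge b\text{ on }B_1(x)\quad\Longrightarrow\quad u(s,x)\ge b'\ \text{ for all }s\ge t+2\mu^{-1}\log b^{-1}+\tau .
\end{equation}

Now let $|x|$ be large. By \eqref{4.2} and the definition of $U$, there is $t>0$ such that
\[
e^{-t/2}P_t\chi_{B_1}(x)\ge\tfrac12e^{-\kappa_+|x|}.
\]
This forces $t\le2\kappa_+|x|+2$, and $t\ge1$ by the Gaussian upper bound. We have $u(1,\cdot)\ge c_A\chi_{B_1}$ and $f\ge0$, so the Harnack inequality gives $u(t+2,\cdot)\ge c_Ae^{-\kappa_+|x|}$ on $B_1(x)$. Then \eqref{4.3} shows that
\[
u(s,x)\ge b'\qquad\text{for all }s\ge(2+2\mu^{-1})\kappa_+|x|+C_A .
\]
This extends to all $x\in\bbR^2$ after we increase $C_A$, by \eqref{4.3} and positivity of $u(1,\cdot)$. If $A^{\beta/2}\ge4+4\mu^{-1}$, it follows that
\begin{equation}\label{4.4}
u(t,x)\ge b'\qquad\text{whenever }|x|\le2A^{5/13-\beta}(t-C_A).
\end{equation}

Finally, let $\zeta'=f_0(\zeta)$ with $\zeta(0)=b'$, so that $\zeta(s)\to1$ as $s\to\infty$. Let $L$ be the Lipschitz constant of $f_0$. If $u(t-s,\cdot)\ge b'$ on $B_l(x)$, then comparison with the equation with reaction $f_0$ gives
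\[
u(t,x)\ge\zeta(s)-e^{Ls}P_s\chi_{\bbR^2\setminus B_l(x)}(x).
\]
For fixed $s$, the last term vanishes as $l\to\infty$, uniformly in $x$. By \eqref{4.4}, we can take $l\to\infty$ as $t\to\infty$, uniformly in $|x|\le A^{5/13-\beta}t$. Letting then $s\to\infty$ proves the first claim. \qed

\end{document}
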